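# Moderate deviations in first-passage percolation from the variance alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** For first-passage percolation on $\mathbb Z^d$ with bounded weights, Lam and Nakajima obtained the tail exponents $d/(1-\chi)$ and $1/(1-\chi)$ under unproved curvature and concentration hypotheses. We remove these hypotheses. A variance bound of order $|x|^{2\theta}$ implies tail bounds around the time constant with exponents exactly $d/(1-\theta)$ and $1/(1-\theta)$, in every direction. A matching variance lower bound gives matching lower bounds on the probabilities (for the lower tail, under a condition on the weight law). Unconditionally, we lower the exponent $3/5$ of Lam and Nakajima to $1/2$, and we show that the nonrandom fluctuations are $O(\sqrt{|x|/\log|x|})$.

## 1. Introduction

Let $d\ge2$. Give the edges of $\mathbb Z^d$ i.i.d. weights $\tau_e$ with a nondegenerate law $\nu$ on $[0,1]$ such that $\nu(\{0\})<p_c$, the bond percolation threshold. Up to scaling, this is the setting of [LN].

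For $p,q\in\mathbb R^d$, let $T(p,q)$ be the passage time between $\lfloor p\rfloor$ and $\lfloor q\rfloor$. The time constant $\mu$ is a norm, and **we measure lengths in this norm**. We write
$$|x|=\mu(x),\qquad Z(p,q)=T(p,q)-\mu(q-p),\qquad Z(x)=Z(0,x).$$
The $\ell^1$ norm is denoted by $|x|_1$.

### 1.1 Previous results

Lam and Nakajima [LN] proved that, for $\chi<a<1$,
$$\mathbb P(Z(Nu)>N^a)=e^{-N^{d\frac{a-\chi}{1-\chi}+o(1)}},\qquad \mathbb P(Z(Nu)<-N^a)=e^{-N^{\frac{a-\chi}{1-\chi}+o(1)}}.\tag{1}$$
They assume that $\operatorname{Var}T(0,x)=|x|^{2\chi+o(1)}$. They also assume:

- stretched exponential concentration on the scale $|x|^{\chi+o(1)}$;
- a bound of the same order on $\mathbb ET(0,x)-\mu(x)$;
- finite and positive curvature of the limit shape at $u$;
- a lower bound on the lower tail at the fluctuation scale.

No law is known to satisfy all these hypotheses. Their unconditional upper tail bound has $3/5$ in place of $\chi$ and applies only in directions of finite curvature. Ganguly and Hegde [GH] obtained the corresponding exponents in planar last-passage percolation, also under curvature and concentration hypotheses.

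In all directions, Gaussian concentration is known on the scale $\sqrt{|x|}$ [Ta], and exponential concentration on the scale $\sqrt{|x|/\log|x|}$ [DHS14]. Alexander [A97] proved $\mathbb ET(0,x)-\mu(x)\le C|x|^{1/2}\log|x|$, and [Te, DK] improved this to $C\sqrt{|x|\log|x|}$. Gangopadhyay [Ga] reduced the loss over a scale of exponential concentration to a factor $(\log|x|)^\eta$, for any $\eta>0$.

For isotropic models, Alexander [A20] removed this loss assuming exponential concentration, and polynomial improvements of the variance bound appear in [BSS23, BSS26, AB]. A lattice counterpart announced in [AB] needs a nondegenerate $C^{2,\alpha}$ condition on $\mu$ that is not known for any law.

### 1.2 New results

The number
$$\chi=\limsup_{|x|\to\infty}\frac{\log(1+\operatorname{Var}T(0,x))}{2\log|x|}\in[0,\tfrac12]$$
is always defined. The following two conditions are used only for lower bounds on the lower tail.

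**(A)** $\nu(\{\tau_-\})<p_c$, where $\tau_-=\min\operatorname{supp}\nu$. This holds if $\nu$ is continuous or if $\tau_-=0$.

**(D)** The support of $\nu$ is an interval, on which $\nu$ has a density bounded away from $0$ and $\infty$.

**Theorem 1 (exponents).** Let $\chi<a<1$.

(i) With no further hypothesis,
$$\liminf_{|x|\to\infty}\frac{\log(-\log\mathbb P(Z(x)>|x|^a))}{\log|x|}=d\,\frac{a-\chi}{1-\chi},$$
$$\liminf_{|x|\to\infty}\frac{\log(-\log\mathbb P(Z(x)<-|x|^a))}{\log|x|}\ge\frac{a-\chi}{1-\chi}.$$
Under (A), the second relation is an equality.

(ii) Suppose that $|u|=1$ and $1+\operatorname{Var}T(0,ru)=r^{2\chi+o(1)}$ as $r\to\infty$. Then the first formula in (1) holds. Moreover, the lower and upper limits in $N$ of $-N^{-d}\log\mathbb P(Z(Nu)>\zeta N)$ are both $\zeta^{d/(1-\chi)+o(1)}$ as $\zeta\downarrow0$.

If (A) also holds, then so does the second formula in (1), and the lower and upper limits of $-N^{-1}\log\mathbb P(Z(Nu)<-\zeta N)$ are both $\zeta^{1/(1-\chi)+o(1)}$.

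Thus, of the unproved hypotheses behind (1), only the existence of the variance exponent remains. The next theorem also removes the $o(1)$.

**Theorem 2 (sharp tails).** Suppose that $\theta\in(0,1)$ and $\operatorname{Var}T(0,x)=O(|x|^{2\theta})$. Then, for all $|x|\ge1$ and $t\ge0$,
$$\mathbb P(Z(x)>t|x|^\theta)\le Ce^{-ct^{d/(1-\theta)}},\qquad \mathbb P(Z(x)<-t|x|^\theta)\le Ce^{-ct^{1/(1-\theta)}}.$$
Suppose also that $|u|=1$ and $\liminf_{r\to\infty} r^{-2\theta}\operatorname{Var}T(0,ru)>0$. Then, for $x=Nu$ and $C\le t\le cN^{1-\theta}$, the first probability is at least $e^{-Ct^{d/(1-\theta)}}$. Under (D), the second is at least $e^{-Ct^{1/(1-\theta)}}$.

For $d=2$ and $\theta=1/3$ these are the Tracy–Widom exponents $3$ and $3/2$.

**Theorem 3 (unconditional bounds).** Let $N=|x|\ge2$, $t>0$ and $\Theta=\frac{t^2}{N}\log(2+\frac Nt)$. Then
$$\mathbb E|Z(x)|\le C\sqrt{N/\log N},\qquad \mathbb P(Z(x)>t)\le Ce^{-c\Theta^d},\qquad \mathbb P(Z(x)<-t)\le Ce^{-c\Theta}.$$

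At $t=N^a$ the upper tail exponent is $d(2a-1)$, in every direction. The unconditional exponent in [LN] is $d(5a-3)/2-o(1)$, in directions of finite curvature. Theorem 3 also gives Gaussian concentration on the scale $\sqrt{N/\log N}$.

These results follow from two general theorems. A *gauge* with indices $0<\alpha\le\beta<1$ is a function $\psi:[0,\infty)\to[1,\infty)$ that is constant on $[0,1]$ and satisfies
$$\lambda^\alpha\le\psi(\lambda r)/\psi(r)\le\lambda^\beta\qquad(\lambda,r\ge1).$$
Our hypothesis is
$$\mathbb E|T(0,z)-\mathbb ET(0,z)|\le\psi(|z|)\quad\text{for all }z\in\mathbb Z^d.\tag{H}$$

**Theorem 4.** Assume (H). There is $C=C(d,\nu,\alpha,\beta)$ such that, for all $x\in\mathbb R^d$ and $J\ge1$:

(a) $\mathbb E|Z(x)|\le C\psi(|x|)$;

(b) $\mathbb P\big(Z(x)>CJ\psi(|x|/J)\big)\le e^{-J^d}$;

(c) $\mathbb P\big(Z(x)<-CJ\psi(|x|/J)\big)\le e^{-J}$.

**Theorem 5.** Assume (H). There is $C=C(d,\nu,\alpha,\beta)$ with the following property. Let $0<\kappa\le\frac12$, $|x|\ge\kappa^{-C}$ and $J\ge\kappa^{-C}$, and suppose that $\operatorname{Var}T(0,x)\ge\kappa^2\psi(|x|)^2$. Then:

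(a) $\mathbb P\big(Z(Jx)>\kappa^CJ\psi(|x|)\big)\ge\exp(-\kappa^{-C}J^d)$;

(b) $\mathbb P\big(Z(Jx)<-J\psi(|x|)\big)\ge\exp(-\kappa^{-C}J)$, provided that either (D) holds, or (A) holds and $\kappa\le1/\log|x|$.

### 1.3 Scope and method

We do not determine $\chi$ or prove that its defining limsup is a limit. Hypothesis (H) concerns all directions, as does the variance hypothesis of [LN]. The conditional upper tail bound of [LN] has a version that is local in the direction and restricted to cylinders; we do not treat that version.

The main new tool is a family of convex bodies defined by $\mu$ itself. They replace the cylinders of width $N^{(1+\chi)/2}$ and scale exactly, whatever the limit shape is.

Several other ingredients adapt known ideas:

- Parallel routes and blockwise FKG bounds are used in [K, LN].
- Chaining and extension of endpoints go back to [BSS14].
- The induction in Lemma 3.1 is close to arguments in [BSS23, AB].
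- The convex hull step in Lemma 5.1 follows [A97, Te].
- Lemma 2.1 is analogous to Caffarelli's centred sections of convex functions.
- Lemma 6.1 is related to Gaussian reverse concentration [V] and to the link between variance and geodesic overlap in [ADS].

## 2. Preliminaries

In Sections 2–6, constants depend only on $d,\nu,\alpha,\beta$. **They do not otherwise depend on the gauge.** This is essential in Section 5.

We use the following known facts. The Harris–FKG inequality is used without further comment.

**(F1)** [K] The function $\mu$ is a norm, and $T(0,nx)/n\to\mu(x)$ almost surely. For $z\in\mathbb Z^d$ we have $\mathbb ET(0,z)\ge\mu(z)$ and $\mathbb P(T(0,z)\le c|z|)\le Ce^{-c|z|}$. In particular, geodesics (minimizing self-avoiding paths) exist.

**(F2)** For $z\in\mathbb Z^d$ with $|z|\ge2$, we have $\mathbb EZ(z)\le C|z|^{1/2}\log|z|$ [A97] and $\operatorname{Var}T(0,z)\le C|z|/\log|z|$ ([DHS15], extending [BKS]).

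**(F3)** The BK inequality [BK, AGH]: the probability that finitely many decreasing events are certified by pairwise disjoint finite edge sets is at most the product of their probabilities.

**(F4)** The radius of a subcritical percolation cluster has an exponential tail [Gr].

Since $|e_i|\le1$, we have $|p-\lfloor p\rfloor|\le d$. By (F1), we can fix $L\ge4d$ such that, with $r=|q-p|$,
$$T(p,q)\le|q-p|_1+d\le L(r\vee1),$$
$$\mathbb P\big(\text{some geodesic from $p$ to $q$ leaves }\{z:|z-p|\le Lr/2\}\big)\le Ce^{-cr}.\tag{2}$$

A symmetric convex body $B$ defines a norm $\|\cdot\|_B$. A *$B$-net* of a set is a maximal subset whose pairwise distances in this norm exceed $1$. Every point of the set is within distance $1$ of the net. By comparing volumes, a translate of $\lambda B$ contains at most $(1+2\lambda)^d$ net points.

### 2.1 Bodies adapted to the norm

For $s>0$, define the symmetric convex body
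$$W(x,s)=\{v:\mu(x+v)+\mu(x-v)\le2\mu(x)+s\}.$$
The triangle inequality gives the following properties.

**(W1)** $[-x,x]+\{|v|\le s/2\}\subset W(x,s)\subset\{|v|\le|x|+s/2\}$.

**(W2)** $W(\lambda x,\lambda s)=\lambda W(x,s)$, and $W(\lambda x,\lambda's)$ increases with both $\lambda,\lambda'>0$.

**(W3)** $[-x,x]+W(\lambda x,s)\subset W((1+\lambda)x,s)$.

**(W4)** If $v\in W(x,s)$, then $W(x+v,s')\subset W(2x,s'+2s)$.

For (W4), use $\mu(2x\pm z)\le\mu(x+v\pm z)+\mu(x-v)$. Note also that if $s\le L|x|$ and $v\in W(x,s)$, then $|v|$ and $|x+v|$ are at most $L|x|$.

The next lemma replaces the curvature hypotheses.

**Lemma 2.1.** Let $W=W(x,s)$. There is a linear functional $\ell$ such that
$$\ell(x)\ge\mu(x)-s,\qquad (\mu-\ell)(v)\ge\frac{s\|v\|_W}{d+1}\quad(v\in\mathbb R^d).$$
Consequently, $(\mu-\ell)(x+v)\le3s$ for $v\in W$.

*Proof.* Let $\mathcal K$ be the set of linear functionals $\ell'\le\mu$ with $\ell'(x)\ge\mu(x)-s$. It is a convex body in the dual space. Let $\ell$ be its centroid.

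Fix $v$ with $\|v\|_W=1$. Choose linear functionals $\ell_0,\ell_+,\ell_-\le\mu$ that agree with $\mu$ at $x,x+v,x-v$, respectively. Put $a_\pm=\mu(x)-\ell_\pm(x)\ge0$. Then
$$\ell_+(v)-\ell_-(v)=s+a_++a_-.$$
With $\lambda=s/(s+a_++a_-)$, both functionals $(1-\lambda)\ell_0+\lambda\ell_\pm$ belong to $\mathcal K$, and their values at $v$ differ by $s$.

By the Minkowski–Radon inequality, the distance from the centroid of a $d$-dimensional convex body to a supporting hyperplane is at least $1/(d+1)$ of the corresponding width. Hence
$$\mu(v)-\ell(v)\ge\max_{\ell'\in\mathcal K}\ell'(v)-\ell(v)\ge s/(d+1).$$
Finally, for $v\in W$, the two nonnegative numbers $(\mu-\ell)(x\pm v)$ have sum at most $s+2(\mu-\ell)(x)\le3s$. ∎

### 2.2 A finite-size criterion

For linear $\ell$, put $T_\ell(p,q)=T(p,q)-\ell(q-p)$. This satisfies the triangle inequality and is additive along geodesics.

A *frame* is a triple $(V,\ell,\sigma)$, where $V\supset\{|v|\le d\}$ is a symmetric convex body, $\ell$ is linear with $\ell(\pm e_i)\le1$ for all $i$, and $\sigma\ge1$. Given a frame and $a\in\mathbb R^d$, define the increasing event
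$$G(a)=\big\{T_\ell(p,q)\ge\sigma(\|q-p\|_V-1)\text{ for all }p,q\in a+5V\big\}.$$

**Lemma 2.2.** There is $\varepsilon_1=\varepsilon_1(d)>0$ such that, if $\sup_a\mathbb P(G(a)^c)\le\varepsilon_1$, then
$$\mathbb P(T_\ell(0,z)\le0)\le Ce^{-\|z\|_V}\qquad(z\in\mathbb Z^d).$$

*Proof.* Cut a geodesic from $0$ to $z\neq0$ into consecutive pieces. End a piece as soon as its displacement has $V$-norm at least $3$, or its $T_\ell$-value is below $-\sigma$, or it reaches $z$. Each piece has displacement at most $4$ and value at least $-2\sigma$. In particular, the number $n$ of pieces is at least $\|z\|_V/4$.

Call a piece *bad* if its endpoints violate the inequality defining $G$. A piece that is neither bad nor last has displacement at least $3$, and hence value at least $2\sigma$. So $T_\ell(0,z)\le0$ forces at least $n/2-1$ bad pieces.

Fix a $V$-net of $\mathbb R^d$, and let $a_i$ be a net point within distance $1$ of the start of piece $i$. Consecutive $a_i$ are within distance $6$, so there are at most $13^{dn}$ possible sequences. If piece $i$ is bad, its edges certify $G(a_i)^c$. The pieces are edge-disjoint, so (F3) bounds the probability by
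$$\sum_{n\ge\|z\|_V/4}(2\cdot13^d)^n\varepsilon_1^{n/2-1}.$$
Choose $\varepsilon_1$ so that $2\cdot13^d\sqrt{\varepsilon_1}=e^{-4}$. ∎

## 3. From first moments to local exponential moments

Call a gauge $\phi$ *admissible* if $\mathbb E|Z(p,q)|\le\phi(|q-p|)$ for all $p,q\in\mathbb R^d$. In Sections 3 and 4, $\phi$ is admissible.

Put $R=40(d+1)$. For $M\in[L,\infty]$ and $r=|q-p|$, define
$$w_M(r)=\min\{M\phi(r),L(r\vee1)\},\qquad D_M(p,q)=p+R\,W(q-p,w_M(r)),$$
$$X_M(p,q)=\big(T_{D_M(p,q)}(p,q)-r\big)_+.$$
Here $T_D$ is the passage time using only paths with all vertices in $D$.

By (W1), $D_M(p,q)$ contains a monotone lattice path from $\lfloor p\rfloor$ to $\lfloor q\rfloor$ that follows the segment. Therefore
$$Z(p,q)\le X_M(p,q)\le L(r\vee1).\tag{3}$$

**Lemma 3.1.** There is $\varepsilon_0>0$ with the following property. Let $M\in[L,\infty]$ and $B\ge1$. If $\mathbb P(X_M(p,q)>B\phi(r))\le\varepsilon_0$ for all $p,q$, then
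$$\mathbb E\exp\frac{X_M(p,q)}{CB\phi(r)}\le2\quad\text{for all }p,q.$$

*Proof.* Fix integers $m>2RL$ and $n$ with $n^\alpha\ge2m$. Put $\varepsilon_0=2^{-n-2}$ and $B'=4LnB$. Write $X=X_M(p,q)$. We prove $\mathbb Ee^{X/(B'\phi(r))}\le2$ by induction on $\lceil r\rceil$. For $r\le n$, this follows from (3).

For $r>n$, split $[p,q]$ into $n$ equal segments, with corresponding variables $X_1,\dots,X_n$. Their domains lie in $D_M(p,q)$, by (W2), (W3) and $1+R/n\le R$. Thus $X\le\sum_iX_i$.

Each of these domains lies within distance $RLr/n$ of its base point. So the $X_i$ with indices in one residue class modulo $m$ are independent. Since $\phi(r)\ge2m\phi(r/n)$, Hölder's inequality over the $m$ classes and the induction hypothesis give
$$\mathbb Ee^{2X/(B'\phi(r))}\le2^{n/m}\le 2^n.$$
By Cauchy–Schwarz,
$$\mathbb Ee^{X/(B'\phi(r))}\le e^{B/B'}+(2^n\varepsilon_0)^{1/2}\le e^{1/4}+\tfrac12<2.\qquad∎$$

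By (2) and Markov's inequality, $\mathbb P(X_\infty>B\phi(r))\le1/B+Ce^{-cr}$. By (3), this probability vanishes when $L(r\vee1)\le B$. So the hypothesis of Lemma 3.1 holds for $M=\infty$ and a large constant $B$. In particular,
$$\mathbb P(Z(p,q)>\lambda\phi(r))\le2e^{-c\lambda}\qquad(\lambda\ge0).\tag{4}$$

**Lemma 3.2.** Let $r=|x|\ge1$, $0<s\le Lr$ and $W=W(x,s)$. Let $\ell$ be linear, with $(\mu-\ell)(x+v)\le b$ for all $v\in W$. Define
$$\Gamma(a)=\sup_{v\in W/3}\max\{T_\ell(a-x,a+v),\,T_\ell(a+v,a+x)\}.$$
Then $\mathbb P(\Gamma(a)>b+\lambda\phi(r))\le Ce^{-c\lambda}$ for all $a\in\mathbb R^d$ and $\lambda\ge0$.

*Proof.* Let $n=\lfloor\log_2r\rfloor$. For $1\le k\le n$, fix a $(2^{-k}W/3)$-net of $W/3$. Given $v\in W/3$, let $v_k$ be a nearest point of the $k$th net, and put $v_0=0$. Consider the translate by $a$ of the chain
$$v,\quad v_n+2^{-n}x,\quad v_{n-1}+2^{-(n-1)}x,\quad\dots,\quad v_0+x.$$
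The first increment lies in $2^{-n}(x+W)$. The subsequent increments lie in $2^{-k}(x+W)$, for $k=n,\dots,1$. Hence the sum of $\mu-\ell$ over all increments is at most $b$.

The first step has length at most $2L$, so its $Z$-value is at most $C$. As $v$ varies, there are at most $e^{4dk}$ possible steps at level $k$. Each has length at most $L2^{-k}r$, and $\phi(L2^{-k}r)\le L2^{-\alpha k}\phi(r)$.

By (4) and a union bound, outside an event of probability $Ce^{-\lambda}$, every step at every level $k$ satisfies
$$Z\le C(\lambda+5dk)2^{-\alpha k}\phi(r).$$
Summing gives $T_\ell(a+v,a+x)\le b+C(1+\lambda)\phi(r)$ for all $v$. For the other term, use the chain $v_0-x,\dots,v_n-2^{-n}x,v$. ∎

**Lemma 3.3.** Let $r=|x|\ge1$, $1\le s\le Lr$ and $W=W(x,s)$. Take $\ell$ from Lemma 2.1. For the frame $(V,\ell,\sigma)=(10(d+1)W,\ell,10s)$,
$$\sup_a\mathbb P(G(a)^c)\le C\phi(r)/s.$$
On $G(p)$, either $Z(p,p+x)>s$, or every geodesic from $p$ to $p+x$ lies in $p+RW$.

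*Proof.* A $(W/3)$-net of $a+5V$ has at most $C$ points. By Markov's inequality and Lemma 3.2 with $b=3s$, outside an event of probability $C\phi(r)/s$, all net points $a_1,a_2$ satisfy
$$Z(a_1-x,a_2+x)\ge-s,\qquad\Gamma(a_1)\le4s.$$
Let $p\in a_1+W/3$ and $q\in a_2+W/3$. Then $\|a_2-a_1+2x\|_W\ge\|q-p\|_W-3$. By Lemma 2.1,
$$T_\ell(p,q)\ge T_\ell(a_1-x,a_2+x)-8s\ge\frac{s\|q-p\|_W}{d+1}-10s.$$
This is the inequality defining $G(a)$.

For the second claim, note that $RW=4V$. Suppose a geodesic leaves $p+4V$, and let $z$ be its first vertex outside. Then $z\in p+5V$. On $G(p)$,
$$T_\ell(p,p+x)=T_\ell(p,z)+T_\ell(z,p+x)\ge3\sigma+2\sigma.$$
Hence $Z(p,p+x)\ge49s$. ∎

**Lemma 3.4.** There is a constant $M\in[L,\infty)$ such that $X=X_M$ and $w=w_M$ satisfy
$$\mathbb E\exp\big(cX(p,q)/w(|q-p|)\big)\le2\quad\text{for all }p,q.$$

*Proof.* If $r\ge1$ and $M\phi(r)\le Lr$, apply Lemma 3.3 with $s=M\phi(r)$. Together with Markov's inequality, it gives $\mathbb P(X_M>M\phi(r))\le C/M$. Fix $M$ so that this is at most $\varepsilon_0$.

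In all other cases, $X_M(p,q)=X_\infty(p,q)$. So the hypothesis of Lemma 3.1 holds with a constant $B$. Combine its conclusion with (3). ∎

## 4. Upper bounds on both tails

**Proposition 4.1.** Parts (b) and (c) of Theorem 4 hold with any admissible gauge $\phi$ in place of $\psi$.

*Proof of (b).* Put $N=|x|$. Rounding up, we may assume that $J$ is an integer. By (3), we may also assume that $N\ge4J$.

**Step 1: a random route.** Let $n$ be the largest integer with $2^{-n}N\ge J$. For $1\le k\le n$, set
$$x_k=2^{-k}x,\qquad t_k=Jw(|x_k|/J),\qquad W_k=W(x_k,t_k).$$
Then $t_k\le L|x_k|$ and $t_k\le t_{k-1}\le2t_k$. By (W2) and the definition of a gauge,
$$W_k\subset W_{k-1}\subset2W_k,\qquad t:=2\sum_{k=2}^nt_k\le CJ\phi(N/J).$$

Let $\xi_k$ be uniform in $W_k/3$, independently of each other and of the weights. Write $\mathbf P,\mathbf E$ for probability and expectation over the $\xi_k$ alone. Consider the polygon with vertices
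$$0,\ \ x_n+\xi_n,\ \dots,\ x_1+\xi_1,\ \ x-x_2+\xi_2,\ \dots,\ x-x_n+\xi_n,\ \ x.$$
Its first and last links have passage time at most $CJ$. For each level $k\in\{2,\dots,n\}$ it has two links, with increments $x_k\pm v$, where $v=\xi_{k-1}-\xi_k\in W_k$. Their lengths add up to at most $2|x_k|+t_k$.

Split each such link into $J$ equal segments by points $P_0,\dots,P_J$, and put
$$S=\mathbf E\sum_{i<J}X(P_i,P_{i+1}).$$
Since $\sum_{k\ge2}2|x_k|\le N$, averaging the triangle inequality gives
$$Z(x)\le CJ+t+\sum_{\text{links}}S.\tag{5}$$

**Step 2: one link.** Fix a link of level $k$. Each of its segments satisfies $w(|P_{i+1}-P_i|)\le Lt_k/J$. By (W2) and (W4),
$$D_M(P_i,P_{i+1})\subset P_i+B,\qquad B:=R(L+2)W_k/J.$$
Take a $B$-net of $\mathbb R^d$, and partition $\mathbb R^d$ into Borel cells $Q_a\subset a+B$ indexed by the net. Define
$$S_a=\mathbf E\sum_{i<J}\mathbf 1_{\{P_i\in Q_a\}}X(P_i,P_{i+1}),\qquad m_a=\sum_{i<J}\mathbf P(P_i\in Q_a).$$
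Then $S=\sum_aS_a$ and $\sum_am_a=J$. The variable $S_a$ depends only on the edges in $a+2B$.

The point $P_i$ is a convex combination of two independent uniform points, and one of the two coefficients is at least $1/2$. Its density is therefore at most $6^d/\operatorname{vol}(W_k)$. Thus
$$m_a\le m:=(6R(L+2))^dJ^{1-d}.$$
For $m_a>0$, Jensen's inequality and Lemma 3.4 give $\mathbb E\exp(cJS_a/(t_km_a))\le2$. A second application of Jensen's inequality gives
$$\mathbb E\exp\big(cJS_a/(t_km)\big)\le2^{m_a/m}.$$

Colour the net with $9^d$ colours so that points of the same colour are at $B$-distance greater than $4$. The variables $S_a$ of one colour are independent. Hölder's inequality over the colours gives, with a smaller $c$,
$$\mathbb E\exp(cJ^dS/t_k)\le2^{J/m}\le e^{J^d}.$$

**Step 3: all links.** Hölder's inequality, with weight $t_k/t$ for each link of level $k$, gives
$$\mathbb E\exp\Big(cJ^dt^{-1}\sum_{\text{links}}S\Big)\le e^{J^d}.$$
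Hence $\sum S\le2t/c$ outside an event of probability $e^{-J^d}$. Now use (5). ∎

*Proof of (c).* Let $J'\ge1$, $r=|x|/J'$ and $s=M'\phi(r)$. Here $M'\ge1$ is a constant large enough that the bound in Lemma 3.3 is at most $\varepsilon_1$. We bound the probability of $\{Z(x)<-J's-d\}$.

If $s>r$, this event is empty because $T\ge0$. Otherwise, take the frame of Lemma 3.3 for $(x/J',s)$. It satisfies
$$\ell(\lfloor x\rfloor)\ge\mu(x)-J's-d,\qquad\|\lfloor x\rfloor\|_V\ge cJ'-1.$$
Lemma 2.2 bounds the probability by $Ce^{-cJ'}$. Take $J'$ to be a large constant multiple of $J$. ∎

## 5. Random fluctuations control nonrandom fluctuations

To finish the proof of Theorem 4, we show that (H) makes $C\psi$ admissible.

Let $U$ be uniform in $[0,1)^d$ and independent of the weights. Define
$$\bar T(y)=T(U,U+y),\qquad h(y)=\mathbb E\max\{\bar T(y),\mu(y)\},\qquad g(y)=h(y)-\mu(y)\ge0.$$
The function $h$ is subadditive on $\mathbb R^d$, because $T(U+y,U+y+y')$ has the law of $\bar T(y')$. Also $h(0)=0$ and $h(\pm e_i)\le1$.

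Since $\mathbb E\lfloor U+y\rfloor=y$, Jensen's inequality and (F1) give $\mathbb E\bar T(y)\ge\mu(y)$. For each $p$, the variables $T(p,p+y)$, $T(0,y)$ and $\bar T(y)$ can be coupled to differ by at most $d$. Consequently,
$$\mathbb E|Z(p,p+y)|\le2g(y)+d,\qquad g(y)\le\mathbb E\bar T(y)\le|y|_1\le L|y|.\tag{6}$$
If $\phi$ is admissible, then $g(y)\le\phi(|y|)$.

The next lemma turns a large value of $g$ at a single point into a frame whose functional exceeds $\mu$ there.

**Lemma 5.1.** There is a constant $C_*$ with the following property. Let $\phi$ be admissible, $0<\kappa\le\frac12$, $0<\eta\le\kappa^{C_*}$ and $r=|x|\ge1/\eta$. Suppose that $g(x)\ge s:=\kappa\phi(r)$. Then there is a frame $(V,\ell,\sigma)$ such that:

(i) $\ell(x)\ge\mu(x)+s/4$, $\ V\supset\kappa^{C_*}W(x,s)$, and $\kappa^{C_*}\phi(r)\le\sigma\le s$.

(ii) Each $G(a)$ is an intersection of at most $\eta^{-2d}$ increasing events. Each of these has probability at least $p_*-C\exp(-c\eta^{-\alpha/2})$, where
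$$p_*=\inf_{|y|\le r}\mathbb P\big(\bar T(y)\ge h(y)-\sigma/8\big).$$

*Proof.* By (6), $s\le Lr$. Put $W=W(x,s)$, and define $\delta,V,\sigma$ by
$$(d+1)L\delta^\alpha=\kappa/2,\qquad V=\frac{\delta}{12}W,\qquad\sigma=\frac{\delta s}{72(d+1)}.$$
Since $\kappa\le\frac12$, we can choose $C_*$ so that the claims about $V$ and $\sigma$ in (i) hold, and so that
$$\eta\le\delta/144,\qquad2\eta s/\delta\le\sigma/8,\qquad d\,\eta^{\alpha/2}\phi(r)\le\sigma/8.\tag{7}$$
As $\eta^\alpha\phi(r)\ge\phi(\eta r)\ge1$, we have $\sigma\ge8d$. Then (W1) gives $V\supset\{|v|\le d\}$. Since $\delta r\ge1$, we also have
$$g(y)\le\phi((d+1)L\delta r)\le s/2\qquad\text{for }y\in(d+1)\delta W.\tag{8}$$

**Step 1: the functional.** Define
$$\hat h(y)=\inf\Big\{\sum_ia_ih(y_i):\ y=\sum_ia_iy_i,\ a_i\ge0,\ y_i\in\delta W\Big\},$$
where the sums are finite. This function is finite and sublinear, and $\hat h\le h$ on $\delta W$. By Carathéodory's theorem for cones in $\mathbb R^{d+1}$, sums with $d+1$ terms suffice.

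Given such a representation of $x$, put $y'=\sum_i(a_i-\lfloor a_i\rfloor)y_i\in(d+1)\delta W$. Subadditivity, (8) and $\mu\le h$ give
$$h(x)\le\sum_i\lfloor a_i\rfloor h(y_i)+\mu(y')+s/2\le\sum_ia_ih(y_i)+s/2.$$
Hence $\hat h(x)\ge\mu(x)+s/2$. By Hahn–Banach, there is a linear $\ell_1\le\hat h$ with $\ell_1(x)=\hat h(x)$.

Let $\ell_0$ be the functional of Lemma 2.1, and set $\ell=\frac56\ell_1+\frac16\ell_0$. Then $\ell(x)\ge\mu(x)+s/4$, and
$$h(y)-\ell(y)\ge\tfrac16(\mu-\ell_0)(y)\ge\sigma\|y\|_V\qquad(y\in\delta W=12V).\tag{9}$$
In particular $\ell(\pm e_i)\le h(\pm e_i)\le1$. So $(V,\ell,\sigma)$ is a frame, and (i) holds.

Let $v\in W$. Applying (8) and (9) to $y=\delta(x-v)/2$ gives $(\mu-\ell)(x-v)\ge-s/\delta$. The two numbers $(\mu-\ell)(x\pm v)$ have sum at most $s$. Therefore
$$(\mu-\ell)(x+v)\le2s/\delta\qquad(v\in W).\tag{10}$$

**Step 2: the events.** An $(\eta W/3)$-net of $a+5V$ has at most $(1+5\delta/(2\eta))^d\le\eta^{-d}$ points. For net points $a_1,a_2$, let $H(a_1,a_2)$ be the event that the inequality defining $G(a)$ holds for all $p,q\in a+5V$ with $p\in a_1+\eta W/3$ and $q\in a_2+\eta W/3$. These events are increasing, and their intersection is $G(a)$.

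Apply Lemma 3.2 to $(\eta x,\eta s)$, with $b=2\eta s/\delta$ and $\lambda=\eta^{-\alpha/2}$. By (7) and (10), we have $\Gamma(a_1),\Gamma(a_2)\le\sigma/4$ outside an event of probability $C\exp(-c\eta^{-\alpha/2})$.

Put $y=a_2-a_1+2\eta x$. Then $y\in12V$, so $|y|\le r$. Since $d\le\sigma/8$, with probability at least $p_*$ we have
$$T(a_1-\eta x,a_2+\eta x)\ge h(y)-\sigma/4.$$
For $p,q$ as above, $\|y-(q-p)\|_V\le36\eta/\delta\le1/4$. When both events occur, the triangle inequality and (9) give
$$T_\ell(p,q)\ge\sigma\|y\|_V-3\sigma/4\ge\sigma(\|q-p\|_V-1).$$
So $H(a_1,a_2)$ occurs, which proves (ii). ∎

**Proof of Theorem 4.** By (H), $\mathbb E|\bar T(y)-\mathbb E\bar T(y)|\le C\psi(|y|)$. Moreover,
$$0\le h(y)-\mathbb E\bar T(y)=\mathbb E(\mu(y)-\bar T(y))_+\le\mathbb E|\bar T(y)-\mathbb E\bar T(y)|.$$
Hence
$$\mathbb E|\bar T(y)-h(y)|\le C\psi(|y|).\tag{11}$$

Let $A=\sup_yg(y)/\psi(|y|)$, and suppose first that $A<\infty$. We show that $A$ is bounded by a constant. We may assume $A\ge d$. By (6), the gauge $\phi=3A\psi$ is admissible. Choose $x$ with $g(x)\ge\phi(|x|)/4$. Again by (6), $|x|\ge3A/(4L)$.

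Take $\kappa=1/4$. Fix a constant $\eta\le\kappa^{C_*}$ so small that the error term in Lemma 5.1(ii), multiplied by $\eta^{-2d}$, is at most $\varepsilon_1/2$. This choice does not depend on $A$.

If $A$ is large, Lemma 5.1 applies and gives $\sigma\ge cA\psi(|x|)$. By (11) and Markov's inequality, $1-p_*\le C/A$. Thus
$$\sup_a\mathbb P(G(a)^c)\le\varepsilon_1/2+C\eta^{-2d}/A.$$
If the right side were at most $\varepsilon_1$, Lemma 2.2 would give
$$\mathbb P\big(T(0,nx)\le\ell(\lfloor nx\rfloor)\big)\to0.$$
This is impossible, because $T(0,nx)/n\to\mu(x)<\ell(x)$. Therefore $A\le C(d,\nu,\alpha,\beta)$.

To remove the assumption $A<\infty$, put $\beta'=\max(\beta,3/4)$ and $\psi_\varepsilon(r)=\psi(r)+\varepsilon(r\vee1)^{\beta'}$. This gauge has indices $\alpha,\beta'$ and satisfies (H). Its corresponding supremum is finite by (F2). So $g(y)\le C\psi_\varepsilon(|y|)$, with $C$ independent of $\varepsilon$. Let $\varepsilon\downarrow0$.

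By (6), $C\psi$ is admissible. This proves (a), and Proposition 4.1 gives (b) and (c). ∎

## 6. Lower bounds

Assume (H), let $\phi=C\psi$ be admissible, and put $r=|x|$. For $1\le J\le|y|$ we have $J\psi(|y|/J)\le J^{1-\alpha}\psi(|y|)$. Together with $|Z(y)|\le L(|y|\vee1)$, Theorem 4 therefore gives
$$\mathbb P\big(|Z(y)|>t\psi(|y|)\big)\le C\exp(-ct^{1/(1-\alpha)})\qquad(y\in\mathbb R^d,\ t\ge0).\tag{12}$$

Below, $r$ and $J$ exceed a sufficiently large power of $1/\kappa$. So does $\psi(r)$, since $\psi(r)\ge r^\alpha$. Constants can be absorbed into powers of $1/\kappa$ because $\kappa\le\frac12$.

### 6.1 Proof of Theorem 5(a)

By Hölder's inequality,
$$\kappa^2\psi(r)^2\le\mathbb EZ(x)^2\le(\mathbb E|Z(x)|)^{2/3}(\mathbb EZ(x)^4)^{1/3}.$$
With (12), this gives $\mathbb E|Z(x)|\ge c\kappa^3\psi(r)$. By (6), $g(x)\ge s:=\kappa_1\phi(r)$, where $\kappa_1=c'\kappa^3$. Apply Lemma 5.1 with $\kappa_1$ in place of $\kappa$, and with $\eta$ chosen below.

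We first bound $p_*$. For $|y|\le r$, let $Y=\bar T(y)-\mu(y)$ and $\varepsilon=\sigma/16$. Then $\mathbb EY\ge0$, and $\mathbb EY^2\le C\phi(r)^2$ by (12). Cantelli's inequality states that
$$\mathbb P(\xi>\mathbb E\xi-\varepsilon)\ge\frac{\varepsilon^2}{\varepsilon^2+\operatorname{Var}\xi}.$$
Apply it to $\xi=Y$ if $\mathbb EY_+\le\varepsilon$, and to $\xi=Y_+$ otherwise. In either case, the event implies $Y\ge\mathbb EY_+-2\varepsilon$. This is the event defining $p_*$, so $p_*\ge c\kappa_1^{2C_*}$.

Take $\eta$ to be a large enough power of $\kappa$ that the error in Lemma 5.1(ii) is at most half of this bound. By FKG,
$$\mathbb P(G(a))\ge\exp(-\kappa^{-C})\quad\text{for all }a.$$

Next, apply Lemma 3.3 to $(Jx,Js)$, and let $G^*$ be the event $G(0)$ for the frame of that lemma. Then
$$\mathbb P(G^*)\ge1-CJ^{\beta-1}/\kappa_1\ge\tfrac12.$$
Return to the frame $(V,\ell,\sigma)$ of Lemma 5.1. A $V$-net $\mathcal N$ of $RJ\,W(x,s)$ has at most $\kappa^{-C}J^d$ points. By FKG,
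$$\mathbb P\Big(G^*\cap\bigcap_{a\in\mathcal N}G(a)\Big)\ge\exp(-\kappa^{-C}J^d).$$

It remains to show that $Z(Jx)>Js/8$ on this event. By Lemma 3.3, either $Z(Jx)>Js$, or a geodesic from $0$ to $Jx$ lies in $RJ\,W(x,s)$.

In the second case, let $z_0=0$, and let $z_{i+1}$ be the first later vertex of the geodesic with $\|z_{i+1}-z_i\|_V\ge1$. Let $z_n$ be the last vertex obtained in this way. Each pair $(z_i,z_{i+1})$, and also $(z_n,Jx)$, lies in $a+5V$ for some $a\in\mathcal N$. Hence
$$T_\ell(z_i,z_{i+1})\ge0,\qquad T_\ell(z_n,Jx)\ge-\sigma.$$
Summing and using Lemma 5.1(i) gives $Z(Jx)\ge Js/4-\sigma>Js/8$. ∎

### 6.2 Reverse concentration

**Lemma 6.1.** Let $r=|x|\ge2$, $T=T(0,x)$ and $0\le\lambda\le1$. Then
$$\log\mathbb Ee^{-\lambda(T-\mathbb ET)}\ge\begin{cases}c\lambda^2\operatorname{Var}T&\text{under (D)},\\ c\lambda^2(\operatorname{Var}T-C)/(\log r)^{2d}&\text{under (A)}.\end{cases}$$

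*Proof.* By bounded convergence, it suffices to prove this for paths restricted to a large finite cube, with constants independent of the cube.

Let $\gamma$ be the first geodesic in a fixed ordering of the self-avoiding paths. Let $I_e(u)$ be the indicator of $\{e\in\gamma\}$ when $\tau_e$ is replaced by $u$. As a function of this one weight, $T$ is nondecreasing and concave, with nonincreasing supergradient $I_e$.

Reveal the edges in an order that is independent of the weights. Let $\mathcal F_e$ record the order and the weights preceding $e$. Put
$$k_e(u)=\mathbb E[T\mid\mathcal F_e,\tau_e=u]-\mathbb E[T\mid\mathcal F_e],\qquad j_e(u)=\mathbb E[I_e(u)\mid\mathcal F_e].$$
Then $k_e$ is nondecreasing and concave, with supergradient $j_e$. It has $\nu$-mean zero and takes values in $[-1,1]$. The martingale decomposition gives
$$\operatorname{Var}T=\sum_e\mathbb E\int k_e^2\,d\nu.\tag{13}$$

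We will construct new weights $\tau'_e$ in the same order. Given the past of the construction, $\tau_e'$ will have a density $1+\rho_e$ with respect to $\nu$. By the chain rule and convexity, the relative entropy of the law of $\tau'$ with respect to that of $\tau$ is at most
$$\mathcal H=\sum_e\mathbb E\int\rho_e^2\,d\nu.$$
Evaluating the new weights along $\gamma$ shows that $\mathbb ET(\tau')\le\mathbb ET-\mathcal G$, where
$$\mathcal G=\sum_e\mathbb E\big[\mathbf 1_{\{e\in\gamma\}}(\tau_e-\tau'_e)\big].$$
The entropy variational inequality now gives
$$\log\mathbb Ee^{-\lambda(T-\mathbb ET)}\ge\lambda\mathcal G-\mathcal H.\tag{14}$$
Both constructions below have a parameter $\vartheta\in[0,\frac12]$.

**Case (D).** Use a deterministic order. Let $F$ be the distribution function of $\nu$, and let its density lie in $[f_-,f_+]$ on the support. Put $K_e(u)=-\int_{[0,u]}k_e\,d\nu\ge0$. Define $\tau'_e$ in the support by
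$$(F+\vartheta K_e)(\tau'_e)=F(\tau_e).$$
Then $\rho_e=-\vartheta k_e$, so $\mathcal H=\vartheta^2\operatorname{Var}T$.

The function $F+\vartheta K_e$ is increasing with slope at most $2f_+$. Hence $\tau_e-\tau'_e\ge\vartheta K_e(\tau_e)/(2f_+)$. Integration by parts and (13) give
$$\mathcal G\ge\frac{\vartheta f_-}{2f_+}\sum_e\mathbb E\int j_eK_e\,du=\frac{\vartheta f_-}{2f_+}\operatorname{Var}T.$$
Take $\vartheta=\lambda f_-/(4f_+)$ in (14).

**Case (A).** Choose $p\in(\nu(\{\tau_-\}),p_c)$, and let $u_0=\min\{u:\nu([0,u])\ge p\}$. Then $\nu([0,u_0))<p_c$ and $\nu((\tau_-,u_0])>0$. For independent $\tau,\tilde\tau$ with law $\nu$, it follows that
$$c_0:=\mathbb E\big[\mathbf 1_{\{\tau\le u_0\}}(\tau-\tilde\tau)_+\big]>0.$$

Order the edges by independent uniform labels in $[0,1]$. Put $q_e=j_e(u_0)$ and $Q=\sum_e\mathbb Eq_e^2$. Using fresh randomness, set $\tau'_e=\min(\tau_e,\tilde\tau_e)$ with probability $\vartheta q_e$, where $\tilde\tau_e$ is an independent copy of $\tau_e$. Otherwise set $\tau'_e=\tau_e$.

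The law of the minimum has density in $[0,2]$ with respect to $\nu$, so $\mathcal H\le\vartheta^2Q$. Also,
$$\mathbf 1_{\{e\in\gamma\}}\ge I_e(u_0)\mathbf 1_{\{\tau_e\le u_0\}},$$
and $(q_e,I_e(u_0))$ is independent of $(\tau_e,\tilde\tau_e)$. Hence $\mathcal G\ge c_0\vartheta Q$. With $\vartheta=c_0\lambda/2$, the right side of (14) is at least $c\lambda^2Q$. It remains to prove
$$\operatorname{Var}T\le C+C(\log r)^{2d}Q.\tag{15}$$
We may assume that $r$ is large.

Let $S_t$ be the set of edges with label below $t$. For a function $Y$ of the weights, define
$$\|Y\|_t^2=\mathbb E\big[\mathbb E[Y\mid S_t,\tau_{S_t}]^2\big].$$
This seminorm is monotone on nonnegative functions and is bounded by the $L^2$ norm. Since $I_e(u_0)$ does not depend on $\tau_e$, conditioning on the label of $e$ gives
$$Q=\int_0^1\sum_e\|I_e(u_0)\|_t^2\,dt.$$

By monotonicity and concavity,
$$\int k_e^2\,d\nu=\iint(k_e(u')-k_e(u))_+^2\,d\nu(u)\,d\nu(u')\le\int j_e^2\,d\nu.$$
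The expectation of the right side equals $\int_0^1b_e(t)\,dt$, where
$$b_e(t)=\mathbb E\big[\mathbb P(e\in\gamma\mid S_t,\tau_{S_t\cup\{e\}})^2\big].$$
The function $b_e$ is nondecreasing, so $\int_0^1b_e\le2\int_0^1tb_e(t)\,dt$. Restricting to the event $\{e\in S_t\}$ shows that $tb_e(t)\le\|\mathbf 1_{\{e\in\gamma\}}\|_t^2$. By (13),
$$\operatorname{Var}T\le2\int_0^1\sum_e\|\mathbf 1_{\{e\in\gamma\}}\|_t^2\,dt.\tag{16}$$

Let $n=\lceil C_1\log r\rceil$. Let $B_e$ be the event that $e\in\gamma$ and every edge of $\gamma$ within graph distance $n$ of $e$ has weight below $u_0$. By (F4), $\mathbb P(B_e)\le Ce^{-cn}$. By (F1), $\mathbb P(e\in\gamma)\le Ce^{-c\operatorname{dist}(0,e)}$ once $\operatorname{dist}(0,e)\ge Cr$. For a large constant $C_1$, it follows that $\sum_e\mathbb P(B_e)\le C$.

Finally, since each $I_f$ is nonincreasing,
$$\mathbf 1_{\{e\in\gamma\}}\le\mathbf 1_{B_e}+\sum_{f:\operatorname{dist}(e,f)\le n}I_f(u_0).$$
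The triangle and Cauchy–Schwarz inequalities give
$$\sum_e\|\mathbf 1_{\{e\in\gamma\}}\|_t^2\le C+Cn^{2d}\sum_f\|I_f(u_0)\|_t^2.$$
Together with (16), this proves (15). ∎

### 6.3 Proof of Theorem 5(b)

Let $Y=-Z(x)/\psi(r)$. Under either hypothesis, Lemma 6.1 and Theorem 4(a) give
$$\log\mathbb Ee^{mY}\ge c\kappa^{2d+2}m^2-Cm\qquad(0\le m\le\psi(r)).$$
Take $m=C'\kappa^{-2d-2}$, with $C'$ so large that $\mathbb Ee^{mY}\ge2e^{(d+2)m}$. By (12), $\mathbb Ee^{2mY}\le\exp(Cm^{1/\alpha})$. The Paley–Zygmund inequality yields
$$\mathbb P(Y\ge d+2)\ge\tfrac14\exp(-Cm^{1/\alpha})\ge\exp(-\kappa^{-C}).$$
Allowing for rounding, $\mathbb P(Z(p,p+x)\le-2\psi(r))\ge\exp(-\kappa^{-C})$ for every $p$.

Split $[0,Jx]$ into $\lfloor J\rfloor$ translates of $[0,x]$ and a remainder. By admissibility, the remainder has $Z\le C\psi(r)$ with probability at least $1/2$. All these events are decreasing. By FKG, with probability at least $\exp(-\kappa^{-C}J)$,
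$$Z(Jx)\le(-2\lfloor J\rfloor+C)\psi(r)<-J\psi(r).\qquad∎$$

## 7. Proofs of Theorems 1–3

**Proof of Theorem 2.** Hypothesis (H) holds with $\psi(r)=A(r\vee1)^\theta$ for some $A$. For $1\le J\le|x|$,
$$J\psi(|x|/J)=AJ^{1-\theta}|x|^\theta.$$
Apply Theorem 4 with $J=c_1t^{1/(1-\theta)}$ and $c_1$ small. If $J<1$, the bounds are trivial. If $J>|x|$, the events are empty.

For the lower bounds, apply Theorem 5 to the vector $x/J$, with $\kappa$ a small constant, $J=C_1t^{1/(1-\theta)}$ and $C_1$ large. The condition $C\le t\le cN^{1-\theta}$ ensures that $J$ and $|x|/J$ are large enough. ∎

**Proof of Theorem 3.** By (F2), hypothesis (H) holds with $\psi(r)=A\sqrt{r/\log(e^2r)}$ for $r\ge1$, where $A$ is a large constant. This gauge has indices $1/4$ and $1/2$. Theorem 4(a) gives the first claim.

For the tails we may assume $t\le LN$. Put $J=c_1\Theta$. If $c_1$ is small, then $N/J\ge2+N/t$, and so
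$$CJ\psi(N/J)\le CA\sqrt{\frac{JN}{\log(2+N/t)}}=CA\sqrt{c_1}\,t\le t.$$
Apply Theorem 4(b) and (c) if $J\ge1$. Otherwise the bounds are trivial. ∎

**Proof of Theorem 1.** Write $N=|x|$, and write the deviation as $\zeta N$. There are two regimes: either $\zeta=N^{a-1}$, or $N\to\infty$ and then $\zeta\downarrow0$. In both, $N\ge\zeta^{-b_0}$ for some fixed $b_0>1/(1-\chi)$.

*Upper bounds.* Theorem 2 applies to every $\theta\in(\chi,1)$. Uniformly in the direction, it bounds the two probabilities by
$$C\exp(-cN^d\zeta^{d/(1-\theta)})\quad\text{and}\quad C\exp(-cN\zeta^{1/(1-\theta)}).$$
Let $\theta\downarrow\chi$.

*Lower bounds when $\chi>0$.* Fix $0<b<1/(1-\chi)$ and a small $\varepsilon>0$. Hypothesis (H) holds with $\psi(r)=A_\varepsilon(r\vee1)^{\chi+\varepsilon}$. We use the indices $\alpha=\chi$ and $\beta=3/4$, so the constant $C$ of Theorem 5 does not depend on $\varepsilon$.

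For (ii), put $r=\zeta^{-b}$, $J=N/r$ and $\kappa=r^{-2\varepsilon}$. For small $\varepsilon$ and then small $\zeta$, the hypotheses of Theorem 5 hold at the vector $ru$. Moreover, $\kappa\le1/\log r$ and
$$\kappa^CJ\psi(r)\ge Nr^{\chi-1-2C\varepsilon}\ge\zeta N.$$
Therefore
$$\mathbb P(Z(Nu)>\zeta N)\ge\exp(-N^d\zeta^{db-2Cb\varepsilon}),$$
and, under (A),
$$\mathbb P(Z(Nu)<-\zeta N)\ge\exp(-N\zeta^{b-2Cb\varepsilon}).$$
Let $\varepsilon\downarrow0$ and then $b\uparrow1/(1-\chi)$.

For (i), choose vectors $y_n$ realizing the limsup that defines $\chi$. Apply the same argument with $r=|y_n|$, $u=y_n/r$, $\zeta=r^{-1/b}$ and $N=\zeta^{-1/(1-a)}$.

*Lower bounds when $\chi=0$.* Put $t=\zeta N$. It suffices to prove the bounds $e^{-Ct^d}$ and $e^{-Ct}$, respectively. By Section 5, $C_\varepsilon(r\vee1)^\varepsilon$ is admissible for every small $\varepsilon>0$. Hence $\mathbb P(|Z(p,q)|>t)\to0$, uniformly over $|q-p|\le N$.

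For the upper tail, choose $\mathbb E\tau_e<b'<b$ with $\nu([b,1])>0$. Let $\Lambda$ be the lattice $\ell^1$-ball of radius $n=\lceil3t/(b-b')\rceil$ about $0$. It does not contain $\lfloor x\rfloor$ when $\zeta$ is small.

Hoeffding's inequality along monotone paths gives $\max_{z\in\Lambda}T(0,z)\le b'n$ with probability tending to one. So the increasing event
$$\min_{z\in\Lambda}T(z,x)\ge\mu(x)-t-b'n$$
has probability at least $1/2$. If, in addition, all edges of $\Lambda$ have weight at least $b$, then $Z(x)\ge(b-b')n-t>t$. FKG gives the bound $e^{-Ct^d}$.

For the lower tail, assume (A). Applying (F1) to the weights $\tau_e-\tau_-$ shows that $\mu(y)\ge(\tau_-+2c)|y|_1$ for all $y$ and some $c>0$.

Take $y=C_1tx/N$ with $C_1$ a large constant; it lies on $[0,x]$ when $\zeta$ is small. Require all weights on a fixed monotone path from $0$ to $\lfloor y\rfloor$ to be at most $\tau_-+c$. This has probability at least $e^{-Ct}$ and forces $Z(0,y)<-2t$. Intersecting with $\{Z(y,x)\le t\}$ and using FKG completes the proof. ∎
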